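# Cooperative jamming, interference and relaying have uncomputable capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the sum secrecy capacity of a two-user multiple-access wiretap channel to within any fixed number of bits. This holds for finite, memoryless, deterministic channels, and also when the second user is only a cooperative jammer. The same is true of the sum capacity of the two-user interference channel and of the capacity of the three-node relay channel. Hence none of these problems has a single-letter solution with computable cardinality bounds, even up to a constant gap. We construct channels whose near-optimal codes must consist of permutations of the time axis satisfying prescribed relations. We then apply the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick.

## 1. Introduction

Tekin and Yener [1] asked how fast independent senders can communicate with a receiver while keeping an eavesdropper ignorant. They found achievable rates for the Gaussian channel and observed that a sender may help most by jamming. For one sender on a finite memoryless channel, the Csiszár–Körner formula [2] answers the question completely. Finding its two-sender analogue has remained open. We show that no computable analogue exists.

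All alphabets are finite, all channels are memoryless, and logarithms are to base 2. The letter $C$ denotes any of the following four quantities. In each case the average error probability must tend to zero.

- **(a) Sum secrecy capacity** of a channel $p(y,z|x_1,x_2)$. Two senders have independent uniform messages $W_1,W_2$ and independent private randomness. The receiver decodes both messages from $Y^n$. We require $I(W_1W_2;Z^n)=o(n)$, the collective secrecy condition of [1].
- **(b) Secrecy capacity with a cooperative jammer.** This is (a) when sender 2 has no message.
- **(c) Sum capacity of an interference channel** $p(y_1,y_2|x_1,x_2)$. Receiver $i$ decodes $W_i$ from $Y_i^n$. There is no secrecy constraint.
- **(d) Capacity of a relay channel** $p(y,y_r|x,x_r)$. Each relay input is a function of the relay's earlier observations.

### Previous results

For (a) and (b), general achievable regions are known [3, 4]. In the Gaussian case, the secure degrees of freedom are known for almost all gains [5], and there are finer bounds [6].

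For (c), capacity is known for a class of deterministic channels [7], and to within one bit per user for Gaussian channels [8]. The Han–Kobayashi region is not optimal in general [9].

For (d), the basic bounds are those of Cover and El Gamal [10]. A general formula proposed in 2026 was refuted by a counterexample [11]. Marton's region for the related broadcast channel was also recently shown to be suboptimal [12].

Such counterexamples exclude one formula at a time. Whether any single-letter formula exists is a question discussed by Körner [13]. Undecidability was known for channels with memory [14], for entanglement-assisted models [15], and for exact questions about networks or entropy vectors of unbounded size [16, 17]. To my knowledge it was not known for the ordinary capacity of any classical finite memoryless channel model with a fixed number of terminals.

### New results

**Theorem 1.** *For each of (a)–(d) there is an algorithm with the following property. Given a Turing machine $T$ and an integer $t\ge1$, it outputs an integer $C^*$ and a channel, as a table of rational probabilities, such that*

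$$T\text{ halts}\ \Longrightarrow\ C=C^*,\qquad\qquad T\text{ does not halt}\ \Longrightarrow\ C\le C^*-t .$$

*In (a)–(c) the channel is deterministic. In (c), $Y_2$ depends only on $X_2$. In (d), the relay observes noise that is independent of all inputs.*

In the halting case of (a) and (b), the rate $C^*$ is attained at finite blocklength with zero error and zero leakage. The theorem therefore holds equally for weak, strong, semantic and perfect secrecy.

Call a *bounded formula* a maximum, over finitely many conditional distributions, of an expression built from entropies by rational linear combinations, minima and maxima. The expression and all alphabet sizes must be computable from the channel. This covers the usual single-letter formulas with cardinality bounds. It also covers their $k$-letter extensions, for any $k$ computable from the channel.

**Corollary 2.** *Statements 1–3 hold for each of (a)–(d) and every integer $t\ge1$.*

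1. *No algorithm, and no bounded formula, gives $C$ to within $t$ bits on all channels.*
2. *Suppose an algorithm, given a channel, enumerates rational upper bounds on $C$. Then on some channel all of its bounds are at least $C+t$.*
3. *If ZFC is consistent, there are a channel and an integer $C^*$ with $C\le C^*-t$ for which ZFC does not prove $C<C^*$.*
4. *It is undecidable whether the cut-set bound of a relay channel is tight.*

### The idea

A helper sends two tables, $A$ and $B$, each with two entries per row. The main sender's codeword $s$ selects one entry from every row, using bit strings $f(s)$ for $A$ and $g(s)$ for $B$. The selected entries of $A$ interfere at the receiver, which also sees the selected entries of $B$.

To reach $C^*$, the selected part of $B$ must reveal the selected part of $A$ and hide the rest. The helper does not know $s$. We show that this forces the $g$-strings of two codewords to be essentially at least as far apart as their $f$-strings (Section 5). For suitable $f$ and $g$, this single inequality forces the code to contain an approximate finite action of a free group with prescribed local behaviour (Section 4). Whether such an action exists is undecidable.

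## 2. Three cited results

Let $K$ be a finite subset of a finitely generated free group, and let $\mathcal D$ be a family of subsets of $K$. In an action of the group, a point $x$ *passes* if $\{w\in K:wx=x\}\in\mathcal D$.

**Theorem A** (Bowen–Chapman–Lubotzky–Vidick [18], Bowen–Chapman–Vidick [19]). *From $T$ one can compute a free group, sets $K$ and $\mathcal D$ as above, and a rational $\gamma_0>0$ with these properties. If $T$ halts, there is an action on a finite nonempty set in which every point passes. Otherwise, in every action on a finite nonempty set, at least a fraction $\gamma_0$ of the points fail.*

This combines [19, Theorem 1.1], a strengthening of $\mathrm{MIP}^*=\mathrm{RE}$, with the quantitative reduction from tailored games to subgroup tests in [18, §§7–8]. A subgroup test there is a distribution on finitely many conditions of the above form. We impose all conditions of positive probability at once. This preserves perfect actions and can only increase the failure probability.

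For $\varphi:\{0,1\}^N\to\{0,1\}$, let $\hat\varphi(U)$, $U\subseteq[N]$, be the Fourier coefficients of $(-1)^\varphi$. Put
$$\eta(\varphi)=\sum_{|U|\ne1}\hat\varphi(U)^2 .$$

**Theorem B** (Friedgut–Kalai–Naor [20]). *There is an absolute integer constant $K_0$ such that, for every $\varphi$, some coordinate $i$ and bit $b$ satisfy $\Pr[\varphi(R)\ne R_i\oplus b]\le K_0\,\eta(\varphi)$, where $R$ is uniform.*

Write $d$ for Hamming distance between bit strings.

**Theorem C** (Marton [21]). *Any random $X\in\{0,1\}^N$ can be coupled with a uniform $R$ so that $\mathbb E\,d(X,R)\le\sqrt{N(N-H(X))/2}$.*

## 3. Reduction to equalities

A *local system* consists of:

- a finite set $\mathcal N$ of *names*, with two distinguished names $e$ and $J$;
- a set $\mathcal R\subseteq\mathcal N^3$;
- a nonempty family $\mathcal L$ of subsets of $\mathcal N^2$, called *labels*.

A *model* is a finite nonempty set $\Omega$ with permutations $(\sigma_w)_{w\in\mathcal N}$ such that $\sigma_e$ is the identity and $\sigma_J$ is a fixed-point-free involution. A point $x$ is *good* if both of the following hold:

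- $\sigma_u\sigma_vx=\sigma_wx$ for all $(u,v,w)\in\mathcal R$;
- for some label $\ell$, we have $\sigma_ux=\sigma_vx$ for all $(u,v)\in\ell$.

Otherwise $x$ is *bad*.

**Lemma 3.** *From $T$ one can compute a local system and a rational $\gamma>0$ with these properties. If $T$ halts, some model has only good points. Otherwise, at least a fraction $\gamma$ of the points of every model are bad.*

*Proof.* Take the data of Theorem A. As letters use the free generators, their formal inverses, $J$, and new letters $\tau_{w,i}$ for $w\in K$ and $i\in\{1,2,3\}$.

Let $\mathcal N$ be the smallest suffix-closed set of strings containing the empty string $e$, all letters, the reduced words in $K$, and all strings $\tau_{w,i}w$ and $J\tau_{w,i}$. Put $(b,v,bv)$ in $\mathcal R$ whenever $b$ is a letter and $bv\in\mathcal N$. Also put $(b,b^{-1},e)$ in $\mathcal R$ for each generator $b$.

For each $D\in\mathcal D$ and each function $i:K\setminus D\to\{1,2,3\}$, include the label
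$$\{(w,e):w\in D\}\ \cup\ \{(\tau_{w,i(w)}w,\ J\tau_{w,i(w)}):w\in K\setminus D\}.$$
Include also the unsatisfiable label $\{(e,J)\}$, so that $\mathcal L\neq\emptyset$.

Suppose $T$ halts. Let $\Omega$ be two disjoint copies of an action in which all points pass, and choose any fixed-point-free involution $\sigma_J$. For $w\in K$, split the ordered pairs $(x,wx)$ with $wx\ne x$ into three classes of pairwise disjoint pairs, by colouring the edges of each cycle. Let $\tau_{w,i}$ act by a permutation sending the pairs in class $i$ onto distinct orbits of $\sigma_J$. Let strings act as products. Then every point is good.

Conversely, suppose a model has a fraction $\rho$ of bad points. Let the free group act through the permutations assigned to its generators. At a good point $x$ we have $\sigma_{b^{-1}}x=\sigma_b^{-1}x$ for each generator $b$. We also have $\sigma_{b_1\cdots b_k}x=\sigma_{b_1}\cdots\sigma_{b_k}x$ for each string in $\mathcal N$. Hence, for $w\in K$, the permutation $\sigma_w$ differs from the action of $w$ on at most a fraction $(|w|+1)\rho$ of the points.

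Let $x$ be good, with a label arising from $D$. For $w\in D$ we have $\sigma_wx=x$. For $w\in K\setminus D$ and $\tau=\tau_{w,i(w)}$ we have $\sigma_\tau\sigma_wx=\sigma_J\sigma_\tau x\ne\sigma_\tau x$, so $\sigma_wx\ne x$.

Thus the fraction of failing points is at most $\rho\,(1+\sum_{w\in K}(|w|+1))$. Take $\gamma=\gamma_0/(1+\sum_{w\in K}(|w|+1))$. ∎

## 4. An undecidable problem about Hamming distances

Maps on symbols act on strings letter by letter. Suppose we are given an alphabet $\mathcal S=\mathcal S_0\times\mathcal S_1\times\mathcal S_2$ with $\mathcal S_0=\{0,1\}^4$, and maps $f,g:\mathcal S\to\{0,1\}^m$.

Write $a:\mathcal S\to\mathcal S_0$ for the projection, called the *payload*. An *encoder* is a map $c:\mathcal S_0^n\to\mathcal S^n$ with $a(c(r))=r$ for all $r$. For $s,s'\in\mathcal S^n$ put
$$d_f(s,s')=d(f(s),f(s')),\qquad d_g(s,s')=d(g(s),g(s')).$$

**Proposition 4.** *From $T$ one can compute such $\mathcal S,f,g$ and a rational $\delta\in(0,1]$ with the following properties.*

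*(i) Each coordinate of $f$ and of $g$ is assigned a layer in $\{0,1,2,3\}$. A coordinate of layer $i\le2$ depends only on the factor $\mathcal S_i$. Coordinates of layer 3 are constant. No coordinate of $g$ has layer 0.*

*(ii) If $T$ halts, there are $n$, an encoder $c$, a permutation $\theta$ of $[n]\times[m]$, and bits $\chi_j$ such that*
$$f(c(r))_j=g(c(r))_{\theta(j)}\oplus\chi_j\qquad\text{for all }r\text{ and }j. \tag{1}$$
*Moreover, the $g$-coordinate $\theta(j)$ has a higher layer than the $f$-coordinate $j$.*

*(iii) If $T$ does not halt, then for every $n$ and every encoder $c$ there are jointly distributed $R,R'$, each uniform on $\mathcal S_0^n$, with*
$$\mathbb E\,d_f(c(R),c(R'))>\mathbb E\,d_g(c(R),c(R'))+\delta n .$$

The ordering of layers is needed only to make the relay causal.

### 4.1 Construction

Take the local system of Lemma 3. Form the following *equations* between ordered pairs of names:
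$$(e,e)\equiv(w,w)\quad(w\in\mathcal N),\qquad\quad (e,u)\equiv(v,w)\quad((u,v,w)\in\mathcal R). \tag{2}$$
In a model with only good points, each equation $(u,v)\equiv(u',v')$ holds in the sense that $\sigma_v\sigma_u^{-1}=\sigma_{v'}\sigma_{u'}^{-1}$.

Next define *tracks*. Each track $p$ has a type $\operatorname{ty}(p)\in\{1,2\}$.

- Each name $w$ has two *main* tracks, $(w,1)$ and $(w,2)$, of types 1 and 2.
- Each equation $(u,v)\equiv(u',v')$ has two *auxiliary* tracks $p,p'$ of its own, of types 1 and 2.

Each such equation also has two *links*, namely the quadruples of tracks
$$(p,p';(u,1),(v,2))\qquad\text{and}\qquad(p,p';(u',1),(v',2)).$$
Number the tracks $0,1,\dots$, and separately number the links $0,1,\dots$.

A symbol of $\mathcal S$ describes two points. If $x$ is one of them, $\bar x$ denotes the other. At each point $x$ the symbol specifies payload bits $r_1(x),r_2(x)$, a bit $y_p(x)$ for every track $p$, and a label $\ell(x)$. These must satisfy
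$$y_{(J,1)}(x)=y_{(e,1)}(\bar x),\qquad\quad y_{(u,1)}(x)=y_{(v,1)}(x)\ \text{ for all }(u,v)\in\ell(x). \tag{3}$$
The factor $\mathcal S_0$ holds the payload, $\mathcal S_1$ holds the auxiliary bits, and $\mathcal S_2$ holds the main bits and labels. The constraints (3) involve only $\mathcal S_2$.

Let $L$ be a positive integer, chosen at the end. At each of the two points, the maps $f$ and $g$ output the following bits.

| One row for each | $f$-bit | $g$-bit | Copies |
|---|---|---|---|
| track $p$ | $r_{\operatorname{ty}(p)}(x)$ | $y_p(x)$ | $L2^p$ |
| label $\ell$ | $\mathbf 1[\ell(x)=\ell]$ | $0$ | $L$ |
| link $k=(p,p';q,q')$ | $y_p(x)\oplus y_{p'}(x)$ | $y_q(x)\oplus y_{q'}(x)$ | $2^k$ |

Give each bit the layer of the factor it reads, and give the zeros layer 3. Then (i) holds, and in every row the $g$-bit has the higher layer.

A string in $\mathcal S^n$ describes the $2n$ points of $\Omega=[n]\times\{0,1\}$.

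### 4.2 Proof of (ii)

Take a model with only good points. Identify it with $[n]\times\{0,1\}$ so that $\sigma_Jx=\bar x$. Define $c(r)$ as follows.

- Put $y_{(w,i)}(x)=r_i(\sigma_wx)$.
- For the equation $(u,v)\equiv(u',v')$, put $y_p=y_{(u,1)}$ and $y_{p'}=y_{(v,2)}$.
- Let $\ell(x)$ be a fixed label witnessing that $x$ is good.

Then (3) holds. We define $\theta$ separately within each copy of each row of the table.

In a track row, the $g$-bits are a fixed permutation of the $f$-bits. In a label row, both sides are independent of $r$, so a choice of $\chi_j$ gives (1). For the first link of an equation, the two sides are identical. For the second link, the $f$-bit at $x$ is $r_1(\sigma_ux)\oplus r_2(\sigma_vx)$. This equals the $g$-bit at $\sigma_{u'}^{-1}\sigma_ux$, because $\sigma_{v'}\sigma_{u'}^{-1}=\sigma_v\sigma_u^{-1}$. ∎

### 4.3 Proof of (iii)

The weights $2^p$ and $2^k$ allow us to separate the rows of the table, by the following lemma.

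**Lemma 5.** *For $0\le p<N$, let $P_p$ be a nonnegative integer-valued function and $Q_p$ a $\{0,1\}$-valued function on a common finite set, with $\sum P_p=\sum Q_p$. Put $\psi=\sum_p2^p(P_p-Q_p)$. Then $\|P_p-Q_p\|_1\le K_N\|\psi_+\|_1$ for all $p$, where $K_N$ is computable from $N$.*

*Proof.* Consider a point where $z=P_p-Q_p\ge1$. The terms of $\psi$ with index below $p$ sum to at least $-(2^p-1)$, and $2^pz-(2^p-1)\ge z$. Hence, at every point,
$$(P_p-Q_p)_+\le\psi_++\sum_{q>p}2^q|P_q-Q_q|.$$
Sum over the set, use $\|P_p-Q_p\|_1=2\|(P_p-Q_p)_+\|_1$, and induct downward on $p$. ∎

Put $\delta=1/L$. Suppose an encoder $c$ satisfies
$$\mathbb E\,d_f(c(R),c(R'))\le\mathbb E\,d_g(c(R),c(R'))+n/L \tag{4}$$
for every coupling of two uniform payloads. We construct a model on $\Omega$ with $O(n/L)$ bad points. **Throughout this proof, implied constants are computable from the local system and do not depend on $n$, $L$ or $c$.**

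Through $c$, regard $y_p(x)$ and $\ell(x)$ as functions of the payload. The payload bits are indexed by $\Gamma=\Gamma_1\sqcup\Gamma_2$, where $\Gamma_i$ is the copy of $\Omega$ indexing $r_i$.

We use couplings $R'=R\oplus\nu$, where the noise $\nu\in\{0,1\}^\Gamma$ is independent of $R$. For a Boolean function $\varphi$ put
$$\operatorname{fl}(\varphi)=\Pr[\varphi(R)\ne\varphi(R')]=\tfrac12\sum_U\hat\varphi(U)^2(1-\mu_U),\qquad \mu_U=\mathbb E(-1)^{\sum_{i\in U}\nu_i}. \tag{5}$$
Define
$$\begin{aligned}
D_1&=\sum_p2^p\sum_x\big[\operatorname{fl}(y_p(x))-\operatorname{fl}(r_{\operatorname{ty}(p)}(x))\big],\\
D_2&=\sum_\ell\sum_x\operatorname{fl}(\mathbf 1[\ell(x)=\ell]),\\
D_3&=\sum_{k=(p,p';q,q')}2^k\sum_x\big[\operatorname{fl}(y_q(x)\oplus y_{q'}(x))-\operatorname{fl}(y_p(x)\oplus y_{p'}(x))\big].
\end{aligned}$$
For every noise law, (4) says
$$L(D_1-D_2)+D_3\ge-n/L. \tag{6}$$
Since $|D_3|=O(n)$, it follows that
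$$D_1-D_2\ge-O(n/L). \tag{7}$$
Note also that $D_2\ge0$.

**Step 1: track bits copy payload bits, and labels are constant.** We use negatively correlated noise, as in the dictatorship test for MAX-CUT [22]. Let the bits of $\nu$ be independent, each equal to 1 with probability $3/4$. Then $\mu_U=(-1/2)^{|U|}$.

For $|U|\ne1$ we have $\mu_U\ge-1/8$, and for $U\ne\emptyset$ we have $\mu_U\le1/4$. So (5) gives
$$\tfrac32\Pr[\varphi=0]\Pr[\varphi=1]\ \le\ \operatorname{fl}(\varphi)\ \le\ \tfrac34-\tfrac3{16}\eta(\varphi).$$
A payload bit has $\operatorname{fl}=3/4$. By (7), therefore,
$$\sum_{p,x}\eta(y_p(x))=O(n/L),\qquad D_2=O(n/L).$$

Let $\ell^*(x)$ be a most likely value of $\ell(x)$. The lower bound on $\operatorname{fl}$ gives
$$\sum_x\Pr[\ell(x)\ne\ell^*(x)]\le\sum_{x,\ell}\Pr[\ell(x)=\ell]\Pr[\ell(x)\ne\ell]=O(n/L). \tag{8}$$
Theorem B gives maps $\pi_p:\Omega\to\Gamma$ and bits $b_{p,x}$ with
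$$\sum_{p,x}\Pr[y_p(x)\ne R_{\pi_px}\oplus b_{p,x}]=O(n/L). \tag{9}$$
Both $R$ and $R'$ are uniform. Hence, under any noise law, replacing the $y_p(x)$ by their approximations in (9) changes $D_1$ and $D_3$ by $O(n/L)$.

**Step 2: the maps $\pi_p$ may be taken to be bijections.** On $\Gamma$ define
$$\psi(i)=\sum_p2^p\big(|\pi_p^{-1}(i)|-\mathbf 1[i\in\Gamma_{\operatorname{ty}(p)}]\big).$$
Take $\nu$ to be the deterministic indicator of $\{\psi<0\}$. Then $D_1=-\|\psi_-\|_1+O(n/L)$, so (7) gives $\|\psi_-\|_1=O(n/L)$. Since $\psi$ sums to zero, $\|\psi_+\|_1=O(n/L)$ as well.

By Lemma 5, the image of $\pi_p$ misses only $O(n/L)$ points of $\Gamma_{\operatorname{ty}(p)}$. Change $O(n/L)$ values of $\pi_p$ to make it a bijection onto $\Gamma_{\operatorname{ty}(p)}$. Estimate (9) remains valid.

**Step 3: the links hold.** For a link $k=(p,p';q,q')$, define two perfect matchings in $\Gamma_1\times\Gamma_2$:
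$$E_k=\{(\pi_px,\pi_{p'}x):x\in\Omega\},\qquad F_k=\{(\pi_qx,\pi_{q'}x):x\in\Omega\}.$$
Put $\psi'=\sum_k2^k(\mathbf 1_{F_k}-\mathbf 1_{E_k})$.

Let $\mathcal M$ be any partial matching in $\Gamma_1\times\Gamma_2$. Choose noise bits that equal 1 with probability $3/4$, agree on each matched pair, and are otherwise independent.

Every $\mu_U$ is now a nonnegative integer power of $-1/2$. Thus $\operatorname{fl}(\varphi)\le3/4$ for every $\varphi$, and so $D_1\le0$. This inequality has no error term, so the factor $L$ in (6) causes no loss, and we get $D_3\ge-n/L$.

For $(i,i')\in\Gamma_1\times\Gamma_2$, the bit $R_i\oplus R_{i'}$ flips with probability $0$ if $(i,i')\in\mathcal M$, and with probability $3/8$ otherwise. Hence
$$D_3=-\tfrac38\sum_{(i,i')\in\mathcal M}\psi'(i,i')+O(n/L).$$
So the sum of $\psi'$ over any matching is at most $O(n/L)$.

The matchings $F_k\cap\{\psi'>0\}$ cover $\{\psi'>0\}$, and there are $O(1)$ of them. Therefore $\|\psi'_+\|_1=O(n/L)$. Lemma 5 gives
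$$|E_k\,\triangle\,F_k|=O(n/L)\qquad\text{for every link }k. \tag{10}$$

**Step 4: the model.** Regard $\alpha_w=\pi_{(w,1)}$ and $\beta_w=\pi_{(w,2)}$ as permutations of $\Omega$. Write $\approx$ when two permutations differ at $O(n/L)$ points. This relation is preserved by inverses and by products of bounded length.

The two links of an equation $(u,v)\equiv(u',v')$ have the same matching $E_k$. So (10) gives
$$\beta_v\alpha_u^{-1}\approx\beta_{v'}\alpha_{u'}^{-1}.$$

Put $\sigma_w=\alpha_e^{-1}\alpha_w$, so that $\sigma_e$ is the identity. The first family of equations in (2) gives $\beta_w\approx\beta_e\sigma_w$. Consequently $\beta_v\alpha_u^{-1}\approx\beta_e\sigma_v\sigma_u^{-1}\alpha_e^{-1}$ for all names $u,v$. The second family now gives $\sigma_u\sigma_v\approx\sigma_w$ for all $(u,v,w)\in\mathcal R$.

For all but $O(n/L)$ points $x$, the terms of (8) and (9) belonging to $x$ and $\bar x$ sum to less than $1/2$. Two distinct payload bits, complemented or not, agree with probability exactly $1/2$. At such a point, (3) therefore forces
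$$\alpha_Jx=\alpha_e\bar x,\qquad\quad \alpha_ux=\alpha_vx\ \text{ for all }(u,v)\in\ell^*(x).$$
That is, $\sigma_Jx=\bar x$, and $x$ satisfies the label $\ell^*(x)$.

Replace $\sigma_J$ by the involution $x\mapsto\bar x$, which changes $O(n/L)$ values. We obtain a model on $2n$ points with at most $K^*n/L$ bad points, where $K^*$ is computable from the local system.

Choose $L>K^*/\gamma$. If $T$ does not halt, this contradicts Lemma 3. So (4) fails for some coupling, which proves (iii). ∎

## 5. From entropy to Hamming distance

Fix the data of Proposition 4, and set
$$\varepsilon=\frac{\delta^2}{32m^2},\qquad h=\Big\lceil \frac{8\lceil\log|\mathcal S|\rceil}{\delta}\Big\rceil,\qquad G=\mathbb F_2^h .$$

A *table* is an element of $G^{[m]\times\{0,1\}}$. For tables $A,B$ and a symbol $s$, define three vectors in $G^m$:
$$A_s=(A_{j,\,f(s)_j})_j,\qquad \bar A_s=(A_{j,\,1\oplus f(s)_j})_j,\qquad B_s=(B_{j,\,g(s)_j})_j .$$
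We use the same notation for blocks of length $n$. Rows are then indexed by $[n]\times[m]$, and each of the three vectors has $nmh$ bits.

**Lemma 6.** *Suppose $T$ does not halt. Let $A,B$ be random blocks of $n$ tables, and let $Q$ be any finite random variable. Let $S\in\mathcal S^n$ be independent of $(A,B,Q)$. Put*
$$\Delta=H(A_S\mid S,B_S,Q)+nmh-H(\bar A_S\mid S,B_S,Q)\ \ge0 .$$
*Then*
$$\min\{H(a(S)),\ H(S)-\Delta/2\}\le(4-\varepsilon)n .$$

*Proof.* Suppose not. Then $H(a(S))>(4-\varepsilon)n$ and $\Delta\le2H(S)\le\delta nh/4$.

For each fixed $s\in\mathcal S^n$, define nonnegative numbers
$$\kappa_1(s)=H(A_s\mid B_s,Q)/h,\qquad \kappa_2(s)=nm-H(\bar A_s\mid B_s,Q)/h,$$
and put $\kappa=\kappa_1+\kappa_2$. By independence, $\mathbb E\kappa(S)=\Delta/h\le\delta n/4$.

Fix $s,s'$. The vectors $A_{s'}$ and $\bar A_s$ use the same table entry in $d_f(s,s')$ rows. Each other entry of $\bar A_s$ has entropy at most $h$. Hence
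$$H(A_{s'}\mid B_s,Q)\ge h\,d_f(s,s')-h\kappa_2(s).$$
The vectors $B_{s'}$ and $B_s$ use different table entries in only $d_g(s,s')$ rows. Hence
$$H(A_{s'}\mid B_s,Q)\le H(B_{s'}\mid B_s)+H(A_{s'}\mid B_{s'},Q)\le h\,d_g(s,s')+h\kappa_1(s').$$
Together these give
$$d_f(s,s')\le d_g(s,s')+\kappa(s)+\kappa(s'). \tag{11}$$

For each payload $r$, choose $s_r$ minimizing $\kappa(s)+m\,d(a(s),r)$, and call the minimum $\lambda(r)$. By Theorem C, $S$ can be coupled with a uniform payload $R$ so that $\mathbb E\,d(a(S),R)\le n\sqrt{2\varepsilon}$. Therefore
$$\mathbb E\lambda(R)\le\delta n/4+mn\sqrt{2\varepsilon}=\delta n/2 .$$

Let $c(r)$ be $s_r$ with its payload replaced by $r$. This is an encoder. The replacement leaves $g$ unchanged and changes at most $m\,d(a(s_r),r)$ bits of $f$. By (11),
$$d_f(c(r),c(r'))\le d_g(c(r),c(r'))+\lambda(r)+\lambda(r')\qquad\text{for all }r,r'.$$
Taking expectations under any coupling of two uniform payloads contradicts Proposition 4(iii). ∎

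## 6. The channels: proof of Theorem 1

We first obtain a gap of $\varepsilon$. In all three channels, $s\in\mathcal S$, $M,N\in G^m$, and $A,B$ are tables. In the proofs, capital letters denote blocks of length $n$.

When $T$ halts, take $c,\theta,\chi$ from Proposition 4(ii), and use the *copying rule*
$$B_{\theta(j),\,b}=A_{j,\,b\oplus\chi_j}\qquad(b=0,1). \tag{12}$$
By (1), for every codeword $s=c(r)$,
$$(B_s)_{\theta(j)}=(A_s)_j . \tag{13}$$
Thus $B_s$ is a fixed rearrangement of $A_s$, although the rule (12) does not depend on $s$.

### 6.1 The multiple-access wiretap channel

Define
$$X_1=(s,M,N),\qquad X_2=(A,B),$$
$$Y=(a(s),\ B_s,\ M+A_s,\ N),\qquad Z=(B_s,\ N+\bar A_s),$$
and put $C^*=4+2mh$.

**Achievability when $T$ halts.** Sender 1 has message $(r,M,N)$ and uses $s=c(r)$. Sender 2 has no message. It draws $A$ uniformly and applies (12).

By (13), the receiver cancels $A_s$ and recovers the message without error. For each fixed message, $A_s$ and $\bar A_s$ are independent and uniform, so $Z$ is uniform. The rate is $C^*$ and the leakage is zero.

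**Converse.** Allow both senders messages and stochastic encoders, and write $W=(W_1,W_2)$. By Fano's inequality and secrecy,
$$H(W)\le\Phi+o(n),\qquad\text{where }\ \Phi=I(W;Y)-I(W;Z).$$
Since $B_S$ is part of both outputs,
$$\Phi\le I(W;Y\mid B_S)\le H(a(S))+2nmh. \tag{14}$$
In particular, $C\le C^*$ always.

For a second bound, put $V=(S,B_S)$. Since $I(W;Z)\ge I(W;Z,S)-H(S)$,
$$\Phi\le H(S)+I(W;M+A_S,N\mid V)-I(W;N+\bar A_S\mid V). \tag{15}$$

Given $V$, the tuples $(W_1,M,N)$ and $(W_2,A,B)$ are independent. Indeed, fixing $S=s$ conditions only sender 1's variables, and then fixing $B_s$ conditions only sender 2's. Consequently,
$$\begin{aligned}
H(M+A_S,N\mid V)&\le nmh+H(N\mid V),\\
H(M+A_S,N\mid V,W)&\ge H(N\mid V,W)+H(A_S\mid V,W_2),\\
H(N+\bar A_S\mid V)&\ge H(N\mid V),\\
H(N+\bar A_S\mid V,W)&\le H(N\mid V,W)+H(\bar A_S\mid V,W_2).
\end{aligned}$$
The second line follows from the chain rule by conditioning further on $M$. The third follows by conditioning further on $A$.

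Substitute these four bounds into (15). With $\Delta$ as in Lemma 6 for $Q=W_2$, we obtain
$$\Phi\le H(S)+nmh-H(A_S\mid V,W_2)+H(\bar A_S\mid V,W_2)=2nmh+H(S)-\Delta. \tag{16}$$

If $T$ does not halt, then (14), (16), $\Delta\ge0$ and Lemma 6 give $\Phi\le n(C^*-\varepsilon)$. Hence $C\le C^*-\varepsilon$ in both (a) and (b).

### 6.2 The interference channel

Define
$$X_1=(s,M),\qquad X_2=(A,B),\qquad Y_1=(a(s),\ B_s,\ M+A_s),\qquad Y_2=A,$$
and put $C^*=4+3mh$.

**Achievability when $T$ halts.** Sender 1 has message $(r,M)$ and uses $s=c(r)$. Sender 2 has message $A$ and applies (12). By (13), the rate pair $(4+mh,\ 2mh)$ is achieved without error.

**Converse.** By Fano's inequality, it suffices to bound
$$\Psi=I(X_1;Y_1)+H(A)$$
for independent blocks $X_1,X_2$. Independence gives $H(Y_1\mid X_1)=H(A_S,B_S\mid S)$ and $H(A)=H(A\mid S)$. Thus
$$I(X_1;Y_1)\le H(a(S))+2nmh-H(A_S\mid S),\qquad H(A)\le H(A_S\mid S)+nmh.$$
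Adding these,
$$\Psi\le3nmh+H(a(S)). \tag{17}$$
So $C\le C^*$ always.

For a second bound, put $u=H(A_S\mid S,B_S)$ and $v=H(\bar A_S\mid S,B_S)$. Then $\Delta=u+nmh-v$ when $Q$ is constant. From $H(Y_1)\le H(S)+H(B_S\mid S)+nmh$ we get
$$I(X_1;Y_1)\le H(S)+nmh-u.$$
We also have two bounds on $H(A)$:
$$H(A)\le2nmh,\qquad H(A)\le H(B_S\mid S)+u+v\le nmh+u+v.$$
Using their average gives
$$\Psi\le3nmh+H(S)-\Delta/2. \tag{18}$$

If $T$ does not halt, then (17), (18) and Lemma 6 give $C\le C^*-\varepsilon$.

### 6.3 The relay channel

The source input is $X=(s,M)$ and the relay input is $B$. At each use, the channel draws a fresh uniform table $A$ and outputs
$$Y_r=A,\qquad Y=(a(s),\ B_s,\ M+A_s).$$
Put $C^*=4+mh$.

**Converse.** In any code, the block $(A,B)$ is independent of the source's block, and $H(A)=2nmh$. So (17) and (18) apply and give
$$I(X;Y)\le nmh+\min\{H(a(S)),\ H(S)-\Delta/2\}.$$
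Hence $C\le C^*$ always. By Lemma 6, $C\le C^*-\varepsilon$ if $T$ does not halt.

**Achievability when $T$ halts.** Send payloads $r^{(1)},\dots,r^{(k)}$ in $k+3$ blocks of length $n$. For $1\le i\le k$ and $l\in\{0,1,2\}$, the source sends the $\mathcal S_l$-component of $c(r^{(i)})$ in block $i+l$. This is allowed because $\mathcal S$ is a product.

For a row $j$, let $l<l'$ be the layers of the $f$-coordinate $j$ and the $g$-coordinate $\theta(j)$. For each $i$:

- the source puts a fresh message symbol in $M_j$ in block $i+l$;
- the relay copies row $j$ of $A$ from block $i+l$ into row $\theta(j)$ of $B$ in block $i+l'$, as in (12).

All unspecified inputs are fixed arbitrarily. The relay is causal because $l<l'$. No row is assigned twice, because $\theta$ is a bijection.

By Proposition 4(i), the two selector bits involved are $f(c(r^{(i)}))_j$ and $g(c(r^{(i)}))_{\theta(j)}$. By (13), the destination therefore learns the noise added to each message symbol. It reads the payloads directly. The rate $kC^*/(k+3)$ is achieved without error, and letting $k\to\infty$ gives $C=C^*$.

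### 6.4 Amplifying the gap

Replace each channel by $k=\lceil t/\varepsilon\rceil$ parallel copies, and replace $C^*$ by $kC^*$.

A code of length $n$ for the new channel is a code of length $kn$ for the old one. In the relay case, the relay simply ignores its most recent observations. So both upper bounds are multiplied by $k$. If $T$ halts, independent copies of the codes above achieve $kC^*$. The gap is now $k\varepsilon\ge t$. This proves Theorem 1. ∎

## 7. Proof of Corollary 2

1. Apply Theorem 1 with gap $2t+1$. An approximation to within $t$ would decide whether $T$ halts. A bounded formula can be evaluated to within one bit by grid search, since entropy on a given alphabet has an explicit modulus of continuity. A bounded formula accurate to $t$ bits would thus give an algorithm accurate to $t+1$ bits.

2. Suppose that on every channel some enumerated bound is less than $C+t$. On the channels of Theorem 1, a bound below $C^*$ would then appear exactly when $T$ does not halt. But the non-halting machines are not recursively enumerable.

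3. If $T$ halts, ZFC proves $C\ge C^*$, by checking the finite object in Proposition 4(ii) and applying the codes of Section 6. By consistency, the machines for which ZFC proves $C<C^*$ are all non-halting. They form a recursively enumerable set, so some non-halting machine is not among them.

4. The cut-set bound is
$$\max_{p(x,x_r)}\min\{I(X,X_r;Y),\ I(X;Y,Y_r\mid X_r)\}.$$
For the channel of Section 6.3, the first term is $H(Y)-mh\le4+mh$. Take the payload, $M$ and $B$ independent and uniform, and fix the other components of $s$. Then both terms equal $4+mh$. So the cut-set bound is always $C^*$, and it is tight exactly when $T$ halts. ∎

**Scope.** The alphabets in Theorem 1 grow with $T$. The theorem excludes a general computable solution of (a)–(d). It does not exclude solutions for special families, such as the scalar Gaussian channels of [1]. It is also consistent with Li's first-order characterizations of capacity regions [23], whose auxiliary variables have no cardinality bounds. Our argument does not settle computability for fixed small alphabets or for the two-receiver broadcast channel.
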